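\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}

\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\cK{\mathcal K}
\def\Tr{\mathrm{Tr}}
\def\rk{\mathrm{rk}}
\def\coker{\mathrm{coker}}
\def\col{\mathrm{col}}
\def\row{\mathrm{row}}
\def\eps{\varepsilon}
\def\mbf{\mathbf}
\def\sq{/\!\!/}

\title[The minimum distance of dual BCH codes]{The Minimum Distance of Dual BCH Codes beyond the Weil Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{12cm}
\begin{center}{\sc abstract:}\end{center}
We determine the asymptotic minimum distance of the dual of the binary BCH code of length $q-1$ and designed distance $q^\gamma$, for every $0<\gamma<1$ other than the transition points $\frac12,\frac23,\frac34,\dots$ It is $(2^{-r}+o(1))q$, where $r=\lfloor 1/(1-\gamma)\rfloor$. The case $r=1$ follows from the bound of Weil, Carlitz and Uchiyama. We also obtain the optimal bound $(1-2^{1-r}+o(1))q$ for binary exponential sums of degree $o(q^{r/(r+1)})$. Both results come from an uncertainty principle over an arbitrary field, for functions whose spectrum lies in a few short arithmetic progressions. Its proof rests on an integrality property of ranks in tensor products of generic block Vandermonde matrices.
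\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

\subsection{Presentation of the results}

\subsubsection{Motivations}

Let $q=2^m$, let $\Tr:\F_q\to\F_2$ be the trace, and set
$$\mathcal C(q,\Delta)=\big\{(\Tr f(x))_{x\in\F_q^*}\ :\ f\in\F_q[x],\ \deg f\leq\Delta,\ f(0)=0\big\}.$$
This is the dual of the primitive narrow-sense binary BCH code of designed distance $\Delta+1$. Denote by $d(q,\Delta)$ its minimum distance. Two estimates are classical \cite[Chapter 9]{MS}.
\begin{enumerate}
\item Weil's theorem \cite{Weil} gives the Carlitz--Uchiyama bound \cite{CU}, namely $d(q,\Delta)\geq \frac12\big(q-(\Delta-1)\sqrt q\big)$. The relative distance is thus $\frac12+o(1)$ when $\Delta=o(\sqrt q)$.
\item Counting the roots of a polynomial gives a lower bound of order $q/\Delta$ for all $\Delta$.
\end{enumerate}
The first estimate is empty as soon as $\Delta\geq\sqrt q+1$, and there the second is at most of order $\sqrt q$. Refinements can be found in \cite{AL,GDL}. Cancellation beyond degree $\sqrt q$ is known for special polynomials, for instance for monomials that satisfy conditions relative to the subfields \cite{BC}. A related square-root barrier, for multiplicative characters of prime fields, was recently passed by Cochrane \cite{Co}. To our knowledge, the limit of $d(q,q^\gamma)/q$ has not been determined in the literature for any $\gamma\in(\frac12,1)$. The purpose of this article is to compute it.

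\subsubsection{The minimum distance and exponential sums}

The code $\mathcal C(q,\Delta)$ contains the shortened Reed--Muller code of order $r$ once $\Delta\geq 2q^{1-1/r}$. We prove that these subcodes account for the minimum distance.

\begin{Th}\label{Th:Code}
Fix $r\geq1$. Let $q=2^m\to\infty$, and assume that $\Delta\geq 2q^{(r-1)/r}$ and $\Delta=o(q^{r/(r+1)})$. Then
$$d(q,\Delta)=\big(2^{-r}+o(1)\big)q .$$
In particular, if $0<\gamma<1$ and $1/(1-\gamma)$ is not an integer, then $d(q,\lfloor q^\gamma\rfloor)/q$ tends to $2^{-\lfloor 1/(1-\gamma)\rfloor}$.
\end{Th}

The lower bound holds in every characteristic.

\begin{Th}\label{Th:Trace}
For all $r\geq1$ and $\eta>0$, there exists $\tau>0$ with the following property. Let $q$ be a power of a prime $p$, let $\Tr:\F_q\to\F_p$ be the trace, and let $f\in\F_q[x]$ have degree at most $\tau q^{r/(r+1)}$. Then the function $\Tr f$ either vanishes identically, or is nonzero at $(2^{-r}-\eta)q$ points at least. In particular, if $p=2$ and $\Tr f$ is not constant, then
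$$\Big|\sum_{x\in\F_q}(-1)^{\Tr f(x)}\Big|\leq\big(1-2^{1-r}+2\eta\big)q .$$
\end{Th}

By Theorem \ref{Th:Code}, the constant $1-2^{1-r}$ is optimal for every $r$.

\subsubsection{An uncertainty principle}

The BCH bound says that a nonzero function on $\Z/N\Z$ has almost full support if its Fourier transform lives on one short progression with difference coprime to $N$. The next theorem is the corresponding statement for $k$ progressions.

\begin{Th}\label{Th:UP}
For all $k\geq1$ and $\eta>0$, there exists $\tau>0$ with the following property. Let $K_0$ be a field, let $\xi_1,\dots,\xi_k\in K_0$ be primitive $N$-th roots of unity, and let $\zeta_1,\dots,\zeta_k\in K_0$ be arbitrary $N$-th roots of unity. Let $T$ be an integer with $1\leq T\leq\tau N$, and let $g_1,\dots,g_k\in K_0[x]$ have degree less than $T$. If the function
\begin{equation}\label{eq:F}
F(n)=\sum_{j=1}^k\zeta_j^{\,n}\,g_j(\xi_j^{\,n}),\qquad n\in\Z/N\Z,
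\end{equation}
is not identically zero, then its support has at least $(2^{1-k}-\eta)N$ elements.
\end{Th}

In characteristic two, the constant $2^{1-k}$ is optimal. In comparison, the inequality of Donoho and Stark \cite{DS}, which only uses the size of the spectrum, gives $N/(kT)$.

\subsubsection{Generic matrices and integrality}

We start from the rank inequality behind the AB method of van Lint and Wilson \cite{vLW}: two spaces of functions that are orthogonal for the weight $F$ cannot both have large dimension on the support of $F$. We apply it in $k$ variables, to $F(i_1+\dots+i_k)$. This is a sum of $k$ functions, each of low degree in one variable, a situation studied for $k=2$ by Polishchuk and Spielman \cite{PS}. Our two spaces are tensor products of column spaces of generic block Vandermonde matrices with twice as many rows as columns.

The main work is to show that their restrictions to the support have asymptotically maximal dimension (Theorem \ref{Th:Rank}). In one variable, a theorem of Crawley-Boevey \cite{CB} attributes any loss of rank to a destabilizing subspace. We prove that the relative dimension of this subspace tends to an \emph{integer}. It is therefore $0$ or $1$, and no loss occurs. The proof uses subobjects in the manner of Harder and Narasimhan \cite{HN}, images of transition maps as in persistence theory \cite{CZ}, and a counting argument modelled on those for entropy and rank over amenable groups \cite{OW,El}.

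\medskip
{\bf Organization of the article:} We end this introduction with the definition of the generic matrices and the statement of Theorem \ref{Th:Rank}. In Section \ref{Sec:Ded}, we deduce from it the three theorems above. Section \ref{Sec:One} contains the analysis in one variable. The integrality property is proved in Section \ref{Sec:Int}, and Theorem \ref{Th:Rank} in Section \ref{Sec:Rank}.

\subsection{Definitions}\label{Sec:Def}

\subsubsection{Generic block Vandermonde matrices}

We are given a field $K_0$, primitive $N$-th roots of unity $\xi_1,\dots,\xi_k\in K_0$, and a set $S\subset\Z/N\Z$. The indices $j=1,\dots,k$ are called \emph{directions}. Let $D_1,\dots,D_k$ be positive integers, let $M$ be a common multiple of these and of $N$, and put $d_j=M/D_j$.

Take independent indeterminates $\Omega_j(i,e)$ for $i\in\Z$ and $0\leq e<d_j$, and extend the notation to all $e\in\Z$ by
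$$\Omega_j(i,e+d_j)=\xi_j^{\,i}\,\Omega_j(i,e).$$
We call $i$ a \emph{row} and $e$ a \emph{column}. Vector spaces are taken over an algebraic closure $K$ of the field generated over $K_0$ by these indeterminates.

\begin{Def}
A \emph{window} is a pair $w=(I,J)$, where $I\subset\Z$ is a finite set of columns and $J\subset\Z$ is a finite set of rows. Its \emph{slope} is $|J|/|I|$. We write $(I,J)\leq(I',J')$ when $I\subset I'$ and $J\supset J'$.

For a tuple $\mbf w=(I_j,J_j)_{j\leq k}$ of windows, $\cK(\mbf w)=\cK_S(\mbf w)$ is the space of the functions $U:\Z^k\to K$ supported in $\prod_j I_j$ such that
$$\sum_{\mbf e\in\Z^k}U(\mbf e)\prod_{j=1}^k\Omega_j(i_j,e_j)=0\quad\text{for all }\mbf i\in\prod_jJ_j\text{ with }i_1+\dots+i_k\in S.$$
\end{Def}

The space $\cK(\mbf w)$ increases with each window. We write $w(c)=\big([0,M),[0,cM)\big)$, where intervals are intervals of integers.

\begin{Th}\label{Th:Rank}
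Fix $k$, and consider a sequence of data $(K_0,N,\xi_1,\dots,\xi_k,S)$ and of integers $T\geq1$ such that $T/N\to0$ and $|S|/N\to\delta$. One can choose $D_1,\dots,D_k$ and $M$, with $T=o(D_j)$ and $2D_j\leq N$, so that along a subsequence
$$1-M^{-k}\dim\cK\big(w(2),\dots,w(2)\big)\longrightarrow\min(1,2^k\delta).$$
\end{Th}

\subsubsection{Symmetries}

Semilinear bijections preserve dimensions, sums and intersections. Those of the next lemma act on the finitely supported functions on $\Z^k$, and they do not depend on the windows.

\begin{Lem}\label{Lem:Sym}
Fix a direction $j$.
\begin{enumerate}
\item There is a semilinear bijection that maps each $\cK_S(\mbf w)$ onto $\cK_S(\mbf w')$, where $\mbf w'$ is obtained by replacing $I_j$ with $I_j+1$.
\item Let $\pi$ be a permutation of $\Z$ such that $\pi(i)\equiv i+s \pmod N$ for all $i$. There is a semilinear bijection that maps each $\cK_S(\mbf w)$ onto $\cK_{S+s}(\mbf w')$, where $\mbf w'$ is obtained by replacing $J_j$ with $\pi(J_j)$.
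\end{enumerate}
\end{Lem}

\begin{proof}
For (1), take an automorphism $\alpha$ of $K$ over $K_0$ that sends $\Omega_j(i,e)$ to $\Omega_j(i,e+1)$ and fixes the indeterminates of the other directions. Apply $\alpha$ to the values of $U$, and translate by one in the variable $e_j$.

For (2), permuting the indeterminates gives an automorphism $\alpha$ such that
$$\alpha\big(\Omega_j(i,e)\big)=\xi_j^{-s\lfloor e/d_j\rfloor}\,\Omega_j(\pi(i),e)\qquad\text{for all }i,e\in\Z.$$
Send $U$ to the function $\mbf e\mapsto\xi_j^{-s\lfloor e_j/d_j\rfloor}\alpha(U(\mbf e))$.
\end{proof}

An \emph{$N$-block} is an interval $[uN,(u+1)N)$ with $u\in\Z$. If $\pi$ rotates each $N$-block cyclically by $s$, it preserves every union of $N$-blocks.

\section{From generic ranks to the minimum distance}\label{Sec:Ded}

In this section, we assume Theorem \ref{Th:Rank}.

\subsection{Orthogonal pairs of generic matrices}

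\begin{Lem}\label{Lem:Dual}
Let $\xi$ be a primitive $N$-th root of unity, let $2D\leq N$, and let $M=Dd$. There is an irreducible variety of pairs $(\omega,\omega')$ of $2M\times d$ matrices, whose two projections are dominant, on which
\begin{equation}\label{eq:Dual}
\sum_{0\leq i<2M}\omega(i,e)\,\omega'(i,e')\,\xi^{ih}=0\qquad(0\leq e,e'<d,\quad 0\leq h\leq2D-2).
\end{equation}
\end{Lem}

\begin{proof}
Let $A_e=[2De,2D(e+1))$. The elements $\xi^i$, $i\in A_e$, are distinct. For $i\in A_e$, put $\omega(i,e)=1$ and $\omega'(i,e)=\prod_{i'\in A_e\setminus\{i\}}(\xi^i-\xi^{i'})^{-1}$, and let the other entries be zero. This is a solution of \eqref{eq:Dual}, by Lagrange interpolation.

At this point, the vectors $(\omega(i,e)\xi^{ih})_i$, for $e$ and $h$ as in \eqref{eq:Dual}, are linearly independent, and the same holds for $\omega'$. So the differential of the equations is surjective in $\omega'$ alone, and also in $\omega$ alone. Hence the point is smooth, and both projections are smooth, thus open, in a neighborhood of it. The unique irreducible component through the point has the required property.
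\end{proof}

\subsection{Proof of Theorem \ref{Th:UP}}

If the theorem fails for some $k$ and $\eta$, there is a sequence of counterexamples with $T/N\to0$. We may assume that $K_0$ is algebraically closed. Let $S$ be the support of $F$.

We first arrange that $|S|/N\geq2^{-k-1}$. The functions of the form \eqref{eq:F} form a vector space invariant under translation, so every union of translates of $S$ is the support of one of them. If $|S|/N<2^{-k-1}$, adding translates one at a time produces a union with density in $[2^{-k-1},2^{-k}]$. After this replacement and an extraction, $|S|/N\to\delta$ with $0<\delta<2^{1-k}$.

Choose the parameters as in Theorem \ref{Th:Rank}. Let $E$ be the set of the $\mbf i\in[0,2M)^k$ with $i_1+\dots+i_k\in S$, so that $|E|=(2^k\delta+o(1))M^k$. The matrix $\big(\prod_j\Omega_j(i_j,e_j)\big)$ with rows $\mbf i\in E$ and columns $\mbf e\in[0,M)^k$ has rank $(\min(1,2^k\delta)+o(1))M^k$. A nonempty Zariski open set of specializations keeps this rank. Apply Lemma \ref{Lem:Dual} in each direction. Since a product of irreducible varieties is irreducible, there are two such specializations $(\omega_j)_j$ and $(\omega'_j)_j$ that satisfy \eqref{eq:Dual} for every $j$.

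In both specialized matrices, delete the columns with $e_j\geq M-Td_j$ for some $j$. This lowers the ranks by $o(M^k)$. Multiply the row $\mbf i$ of the second matrix by $\prod_j\zeta_j^{-i_j}$. If $x$ and $y$ are columns of the two resulting matrices, regarded as functions on $[0,2M)^k$, then
$$\sum_{\mbf i\in[0,2M)^k}F(i_1+\dots+i_k)\,x(\mbf i)\,y(\mbf i)=0 .$$
Indeed, for the $j$-th term of \eqref{eq:F}, the sum over $i_j$ is a linear combination of the sums \eqref{eq:Dual}. The two column spaces are therefore orthogonal for a nondegenerate bilinear form on $K^E$. This yields $2\min(1,2^k\delta)\leq2^k\delta$, which contradicts $0<\delta<2^{1-k}$. \qed

\subsection{Proof of Theorems \ref{Th:Trace} and \ref{Th:Code}}

\begin{proof}[Proof of Theorem \ref{Th:Trace}]
We may assume that $\deg f\geq1$. Then $\tau q\geq1$, and $q$ is large if $\tau$ is small. Let $q=p^m$, $N=q-1$ and $k=r+1$, and let $\xi$ generate $\F_q^*$. Split $[0,m)$ into $k$ intervals $[m_j,m_{j+1})$, possibly empty, of length at most $\lceil m/k\rceil$. Then
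$$\Tr f(\xi^n)=\sum_{j=1}^k\ \sum_{m_j\leq i<m_{j+1}}f(\xi^n)^{p^i}=\sum_{j=1}^kg_j(\xi_j^{\,n}),\qquad \xi_j=\xi^{p^{m_j}},$$
where $\deg g_j\leq p^{\lceil m/k\rceil-1}\deg f\leq\tau q$. Since $\deg f<q-1$, we have $\sum_x\Tr f(x)=0$, so the support of $\Tr f$ is not $\{0\}$. The first statement now follows from Theorem \ref{Th:UP} with $\eta/2$ in place of $\eta$. For the second, apply it to $f$ and to $f+\lambda$, where $\Tr\lambda=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Code}]
The lower bound is given by Theorem \ref{Th:Trace}. For the upper bound, let $F(x)=\prod_{i=1}^r\Tr(\lambda_ix)$, with $\lambda_1,\dots,\lambda_r$ linearly independent over $\F_2$. This function has weight $2^{-r}q$, and $F=\Tr(\lambda F)$ if $\Tr\lambda=1$.

Modulo $x^q-x$, each exponent of $F$ is nonzero and has at most $r$ binary digits equal to one. Its $m$ digits thus contain a cyclic run of at least $m/r-1$ zeros. Inside the trace, a monomial can be replaced by its square, which rotates the digits. So we can make every exponent smaller than $2q^{1-1/r}$, and $F\in\mathcal C(q,\Delta)$.
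\end{proof}

The same functions show that the constant of Theorem \ref{Th:UP} is optimal for $k=r+1$.

\section{Linear systems in one direction}\label{Sec:One}

From now on, the data form a sequence as in Theorem \ref{Th:Rank}. Its index $\nu$ is omitted from the notation. A \emph{rational set} $\Pi$ is a nonempty finite union of real intervals $[x,y)$ with rational endpoints, independent of $\nu$. We write $|\Pi|$ for its measure, and $M\Pi$ for the set of integers in its dilate. A window is \emph{macroscopic} if it has the form $(M\Pi,M\Pi')$ for rational sets $\Pi$ and $\Pi'$.

\subsection{Systems and stars}

\begin{Def}
A \emph{system} consists of finitely many tuples $\mbf w^\alpha$ of macroscopic windows, and of finitely many homogeneous linear relations with integer coefficients between unknowns $U_\alpha$. Its solutions are the families $U_\alpha\in\cK(\mbf w^\alpha)$ that satisfy the relations. It is \emph{pure} in direction $j$ if all the $\mbf w^\alpha$ have the same window in that direction.
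\end{Def}

There are countably many systems. Fix a direction $j$, and drop the index from $\Omega_j,\xi_j,D_j,d_j$. The solutions of a pure system with common window $w=(I,J)$ can be written as
\begin{equation}\label{eq:Sol}
\Big\{(V_e)\in W^I\ :\ \sum_{e\in I}\Omega(i,e)V_e\in W_{i \bmod N}\ \text{ for all }i\in J\Big\}.
\end{equation}
Here $W$ is the space of the families of functions on $\Z^{k-1}$ that have the prescribed supports and satisfy the relations. The subspace $W_s$ is cut out by the conditions in which the rows of the other directions have their sum in $S-s$. These spaces involve neither $w$ nor the indeterminates of direction $j$, and $\dim W=O(M^{k-1})$.

\begin{Def}
A \emph{star} $R$ is a finite-dimensional space $R_*$, called its center, together with linear maps $\rho_s:R_*\to R_s$, $s\in\Z/N\Z$, into finite-dimensional spaces.
\end{Def}

Stars are the representations of a quiver, so they form an abelian category. We use the following case of the main theorem of \cite{CB}.

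\begin{Th}[Crawley-Boevey]\label{Th:CB}
Let $R$ be a star over an algebraically closed field, let $t,d\geq1$, and let the $\pi_s$ be $bt\times bd$ matrices of independent indeterminates. Then
$$\lim_{b\to\infty}\frac1b\dim\bigcap_s\ker(\rho_s\otimes\pi_s)=\max_{V\subset R_*}\Big(d\dim V-t\sum_s\dim\rho_sV\Big).$$
\end{Th}

In the notation of \cite{CB}, the intersection is the space of homomorphisms from the fixed representation $\big(R_*^\vee\to\coker\,\rho_s^\vee\big)_s$ to the general representation $(\pi_s)_s$.

We shall choose a divisor $B=B_j$ of $D$ such that every fixed integer eventually divides both $D/B$ and $M/N$. For a macroscopic window $w=(I,J)$ and $\nu$ large, $J$ is then a union of $N$-blocks, and the intervals of $I$ have endpoints divisible by $dB$. Let $I^\circ$ be the set of the $e\in I$ such that $B$ divides $\lfloor e/d\rfloor$. For a star $R$, define $H^0(R,w)$ and $H^1(R,w)$ as the kernel and the cokernel of
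\begin{equation}\label{eq:Cx}
R_*^{I^\circ}\longrightarrow\bigoplus_{i\in J}R_i,\qquad (v_e)\longmapsto\Big(\sum_{e\in I^\circ}\Omega(i,e)\,\rho_i(v_e)\Big)_{i\in J},
\end{equation}
where the indices of $R_i$ and $\rho_i$ are read modulo $N$. This complex is exact as a functor of $R$, so short exact sequences of stars give long exact sequences. It is also functorial in $w$. Its Euler characteristic is
$$\chi(R,w)=|I|\,a(R)-|J|\,b(R),\qquad a(R)=\frac{\dim R_*}{B},\qquad b(R)=\frac1N\sum_s\dim R_s .$$

The \emph{star of a pure system} is the star $G$ with $G_*=W^{[0,B)}$, $G_s=W/W_s$, and $\rho_s(V_0,\dots,V_{B-1})=\sum_h\xi^{sh}V_h \bmod W_s$. With this definition, the space \eqref{eq:Sol} is $H^0(G,w)$.

\subsection{Choice of the parameters}

\begin{Prop}\label{Prop:Par}
One can choose $B_j$, $D_j$ and $M$, with the above divisibility properties and with $T=o(D_j)$ and $2D_j\leq N$, so that the star $G$ of every pure system with common window $w$ satisfies
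\begin{equation}\label{eq:Flat}
\dim H^0(G,w)=\max_{R\subset G}\chi(R,w)+o(M^k).
\end{equation}
The same choice can serve for the systems formed with the directions $j_0,\dots,k$ only, for every $j_0$, with $M^{k-j_0+1}$ in place of $M^k$.
\end{Prop}

\begin{proof}
The inequality $\geq$ holds with no error, since $H^0(R,w)\subset H^0(G,w)$.

Enumerate the pairs formed by a system and a direction in which it is pure. For the last statement, it suffices to include in this list the systems with fewer directions. Let $n\to\infty$ so slowly that $2T(n!)^n\leq N$. Among the first $\lfloor\sqrt n\rfloor$ pairs, retain those whose rational sets have denominators dividing $n!$. Every pair is eventually retained. For $\mbf z\in\{1,\dots,n\}^k$, put
$$B_j=T(n!)^{z_j-1},\qquad D_j=T(n!)^{z_j},\qquad B'_j=T(n!)^{z_j+1}.$$

\emph{Step 1: the choice of $M$.} Temporarily allow a separate value $M_j$ of $M$ in each direction, a multiple of $NT(n!)^{n+1}$. We claim that, for a retained system, the dimension of the solution space divided by $\prod_j M_j$ does not increase when $M_j$ is replaced by $bM_j$.

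To see this, cut each interval of rows $[u\,bM_j/n!,(u+1)\,bM_j/n!)$ into $b$ equal consecutive pieces, and color the pieces $1,\dots,b$. Color the columns according to a partition of their residues modulo $bd_j$ into $b$ equal parts. Set $\Omega_j(i,e)=0$ when the colors of $i$ and $e$ differ. The specialized system is a direct sum of $b$ copies of the initial one. As specialization cannot decrease the dimension of the solution space, the claim follows.

Hence there is a common value $M$ for which this ratio is within $1/n$ of its infimum over all $(M_j)_j$, for all $\mbf z$ and all retained pairs. It is then within $1/n$ of its limit when a single $M_j$ is multiplied by $b\to\infty$.

Consider a retained pair, with window $w=(M\Pi,M\Pi')$ of slope $c$. For a finite set $A\subset\Z$, let
$$\Phi(A)=\max_{V\subset W^A}\Big(\frac{\dim V}{|A|}-\frac cN\sum_s\dim\rho_sV\Big),$$
where $\rho_s\big((V_h)_{h\in A}\big)=\sum_h\xi^{sh}V_h \bmod W_s$. This number is unchanged by an extension of the algebraically closed ground field. Theorem \ref{Th:CB}, applied to the star with center $W^{D\Pi}$, gives the first of the two relations
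\begin{equation}\label{eq:Step1}
\dim H^0(G,w)\leq|I|\,\Phi(D\Pi)+M^k/n,\qquad \max_{R\subset G}\chi(R,w)=|I|\,\Phi([0,B)).
\end{equation}
The second one holds by definition.

\emph{Step 2: comparison of scales.} We can also write
$$\Phi(A)=\max_{(W'_s)}\Big(\dim W-\frac{\rk(A)}{|A|}-\frac cN\sum_s\dim W'_s/W_s\Big),$$
where $W_s\subset W'_s\subset W$, and $\rk(A)$ is the rank of the evaluation map $W^A\to\bigoplus_sW/W'_s$. The set function $\rk$ is monotone, submodular and invariant under translation. Subadditivity gives
\begin{equation}\label{eq:Mono}
0\leq\Phi([0,u))\leq\Phi([0,u'))\leq\dim W\qquad\text{whenever $u$ divides $u'$.}
\end{equation}
At most $B'+\mathrm{diam}\,A$ translates of $A$ meet $[0,B')$, and they cover each of its points $|A|$ times. Shearer's inequality \cite{CGFS}, whose proof only uses monotonicity and submodularity, yields $|A|\,\rk([0,B'))\leq(B'+\mathrm{diam}\,A)\,\rk(A)$. Therefore
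\begin{equation}\label{eq:Shearer}
\Phi(D\Pi)\leq\Phi([0,B'))+\dim W\cdot\mathrm{diam}(\Pi)/n! .
\end{equation}

\emph{Step 3: the choice of $\mbf z$.} Take $\mbf z$ uniformly at random. For a pair with direction $j$, the function $\Phi$ does not depend on $z_j$. By \eqref{eq:Mono}, the difference $\Phi([0,B'_j))-\Phi([0,B_j))$ is nonnegative and has mean at most $2\dim W/n$. As at most $\sqrt n$ pairs are retained, some $\mbf z$ makes this difference at most $2\dim W/\sqrt n$ for each of them. With \eqref{eq:Step1} and \eqref{eq:Shearer}, this proves \eqref{eq:Flat}.
\end{proof}

These parameters are fixed for the rest of the article.

\subsection{Destabilizing substars}

For $t>0$, the function $a-tb$ is additive in short exact sequences. The substars of $R$ that maximize it are therefore closed under sums. Let $R^t$ be the largest one. Every quotient of $R^t$ satisfies $a-tb\geq0$. It follows that a morphism $R\to R'$ maps $R^t$ into $R'^{\,t}$, and that $R^t\subset R^{t'}$ when $t\geq t'$.

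\begin{Lem}\label{Lem:Van}
Assume that a star $R$ satisfies \eqref{eq:Flat} for all macroscopic windows. Let $t>0$ be rational and let $w$ be macroscopic.
\begin{enumerate}
\item If $w$ has slope at most $t$, then $\dim H^1(R^t,w)=o(M^k)$.
\item If $w$ has slope at least $t$, then $\dim H^0(R/R^t,w)=o(M^k)$.
\end{enumerate}
\end{Lem}

\begin{proof}
If the slope equals $t$, then
$$\chi(R^t,w)\leq\dim H^0(R^t,w)\leq\dim H^0(R,w)=\chi(R^t,w)+o(M^k).$$
This gives (1), and the long exact sequence gives (2). The general case follows, because deleting rows induces a surjection on $H^1$ and an injection on $H^0$.
\end{proof}

\section{An integrality property}\label{Sec:Int}

\subsection{Statement}

We are going to differentiate $\cK$ in one direction after another, by adding a small set of columns or deleting a small set of rows. For two subspaces $Y$ and $Z$ of a vector space, write $Y\sq Z=Y/(Y\cap Z)$. Inclusions $Y\subset Y'$ and $Z\subset Z'$ induce a map $Y\sq Z\to Y'\sq Z'$. We use the same notation for substars.

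A \emph{probe} is a nonempty finite set $P\subset\Z$. Put $p_-=\min P$ and $p_+=1+\max P$. Given a real $c>2$ and $\eps\in\{1,\frac12,\frac13,\dots\}$, let $c_\eps=\eps\lceil c/\eps\rceil$. We define two windows $v\leq\tilde v$, in one of the following two ways.
\begin{itemize}
\item \emph{Column type:} $v=\big([p_-,M+p_+),[0,c_\eps M)\big)$, and $\tilde v$ is obtained by adding the columns $2M+P$.
\item \emph{Row type:} $v=\big([0,M),[p_+,c_\eps M+p_-)\big)$, and $\tilde v$ is obtained by deleting the rows $M+P$.
\end{itemize}
Both windows increase with $P$. Translating $P$ translates their columns in the first case, and their rows in the second.

\begin{Def}\label{Def:Quot}
A \emph{quotient of stage $\ell$} is a family of spaces $X=Y\sq Z$ that depends on $\eps_1,\dots,\eps_\ell$, on probes $P_1,\dots,P_\ell$ and on windows $w_{\ell+1},\dots,w_k$, and that is obtained by the following rules.

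The quotient of stage $0$ is $\cK\sq0$. Let $X$ have stage $\ell<k$, and display only its window in direction $\ell+1$. Choose a type and reals $c>c'>2$. For $\eps=\eps_{\ell+1}$ and $P=P_{\ell+1}$, let $v,\tilde v$ be the windows associated with $c$, and $v',\tilde v'$ those associated with $c'$. The \emph{derived quotients}
$$X^+(P)=Y(\tilde v)\sq\big(Y(v')+Z(\tilde v')\big),\qquad X^-(P)=\big(Y(v)\cap Z(\tilde v)\big)\sq Z(v')$$
have stage $\ell+1$. According to the type, we denote them by $X^\pm_\col$ or $X^\pm_\row$.
\end{Def}

Numerators and denominators increase with the probes and the windows, which gives transition maps. In terms of these maps,
\begin{equation}\label{eq:Der}
\begin{aligned}
X^+(P)&=\mathrm{im}\Big(\coker\big(X(v)\to X(\tilde v)\big)\longrightarrow\coker\big(X(v')\to X(\tilde v')\big)\Big),\\
X^-(P)&=\mathrm{im}\Big(\ker\big(X(v)\to X(\tilde v)\big)\longrightarrow\ker\big(X(v')\to X(\tilde v')\big)\Big).
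\end{aligned}
\end{equation}

Fix a nonprincipal ultrafilter on the positive integers, along which all limits in $\nu$ and in $1/\eps_j$ are taken. For a family of spaces $V$, set
$$\dim_\ell V=\lim_{\eps_\ell\to0}\cdots\lim_{\eps_1\to0}\ \lim_{\nu}\ \frac{\dim V}{\eps_1\cdots\eps_\ell\,M^k}\ \in[0,\infty].$$
Note the order of the limits. The function $\dim_\ell$ is additive in short exact sequences. We can thus argue \emph{modulo null families}, that is, in the quotient of the abelian category of families by the Serre subcategory where $\dim_\ell=0$. The \emph{defect} of a map is $\dim_\ell\ker+\dim_\ell\coker$.

The arguments of a quotient are called \emph{macroscopic} when the windows are macroscopic and $P_j=\eps_jM\Pi_j$ for rational sets $\Pi_j$. There are countably many such arguments.

\begin{Def}
A quotient $X$ of stage $\ell$ is \emph{regular} if the following holds at all macroscopic arguments.
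\begin{enumerate}
\item[(R1)] \emph{Finiteness:} $\dim_\ell X<\infty$.
\item[(R2)] \emph{Additivity:} if $\Pi_j$ is the disjoint union of rational sets $\Pi$ and $\Pi'$, then the map $X(\Pi)\oplus X(\Pi')\to X(\Pi_j)$ has defect $0$.
\item[(R3)] \emph{Continuity:} if $\mbf w^n\leq\mbf w$ are tuples of macroscopic windows whose rational sets converge in measure to those of $\mbf w$, then the defect of $X(\mbf w^n)\to X(\mbf w)$ tends to $0$.
\end{enumerate}
We denote by $\theta(X)$ the value of $\dim_\ell X$ when every $\Pi_j$ is $[0,1)$ and every window is $w(2)$.
\end{Def}

The quotient of stage $0$ is regular, as one sees by counting unknowns and equations.

\begin{Th}\label{Th:Int}
Let $X$ be a regular quotient of stage $\ell\geq1$ whose first derivation is of column type. Then $\theta(X)$ is an integer.
\end{Th}

This follows by descending induction on $\ell$ from the next two propositions, since $\Z$ is closed in $\mathbb R$.

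\begin{Prop}\label{Prop:Step}
Let $X$ be a regular quotient of stage $\ell<k$. For almost every pair $c>c'>2$, the four derived quotients are regular. Moreover, when $c\to2$ along such pairs with $c'<(c+2)/2$,
$$\theta(X^+_\col)-2\theta(X^+_\row)-\theta(X^-_\col)+2\theta(X^-_\row)\longrightarrow\theta(X).$$
\end{Prop}

\begin{Prop}\label{Prop:Last}
Theorem \ref{Th:Int} holds for $\ell=k$.
\end{Prop}

\subsection{Proof of Proposition \ref{Prop:Step}}

We work in direction $\ell+1$, modulo the families that are null for $\dim_\ell$. All the arguments other than the window $w$ in this direction are macroscopic.

\subsubsection{A presentation by stars}

The spaces $Y(w)$ and $Z(w)$ are built by sums and intersections from spaces $\cK(\mbf w)$ that all have the window $w$ in direction $\ell+1$. Each of them is thus the image of the solution space of a pure system under an integer linear combination of the unknowns, which we call the output. Indeed, for a sum one juxtaposes two systems and adds their outputs, and for an intersection one requires that their outputs agree.

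Let $G$ be the star of the system for $Y$. Let $G'$ be the star of the system for $Y\cap Z$ obtained in this way, and let $\varphi:G'\to G$ forget the unknowns that come from $Z$. Then
$$X(w)=\coker\big(H^0(G',w)\to H^0(G,w)\big).$$
Put $L=\ker\varphi$. It contains, with the same center, the star of the system in which the unknowns that come from $Y$ are moreover set to zero. So $G$, $G'$ and $L$ satisfy \eqref{eq:Flat} for each fixed value of $\eps_1,\dots,\eps_\ell$. The spaces of Lemma \ref{Lem:Van} are therefore null for these three stars. The whole construction is functorial in the other arguments.

For rational $t\geq t'>0$, define
$$Q^+_{t,t'}=G^t\sq\varphi(G'^{\,t'}),\qquad Q^-_{t,t'}=(L\cap G'^{\,t})\sq L^{t'}.$$
The star $Q^\pm_{t,t'}$ is the image of $Q^\pm_{t,t}\to Q^\pm_{t',t'}$. For a star $R$, let $\bar a(R)$ and $\bar b(R)$ be the limits of $Ma(R)$ and $Mb(R)$ under the normalization that defines $\dim_\ell$. They may be infinite for $G$.

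\subsubsection{An Euler characteristic formula}

\begin{Lem}\label{Lem:Euler}
For $t>t'$, the numbers $\bar a(Q^\pm_{t,t'})$ and $\bar b(Q^\pm_{t,t'})$ are finite. If the other arguments are those that define $\theta(X)$, and $t\to2$ with $2<t'\leq(t+2)/2$, then
$$(\bar a-2\bar b)(Q^+_{t,t'})-(\bar a-2\bar b)(Q^-_{t,t'})\longrightarrow\theta(X).$$
\end{Lem}

\begin{proof}
At the window $w(t)$, Lemma \ref{Lem:Van} identifies $X(w(t))$ with the cokernel of $H^0(G'^{\,t})\to H^0(G^t)$. It also shows that $H^1$ vanishes on $L^t$, on $G'^{\,t}$, and hence on $\varphi(G'^{\,t})$. By the long exact sequences,
\begin{gather*}
H^0(G^t)/H^0(\varphi (G'^{\,t}))=H^0(Q^+_{t,t}),\\
\coker\big(H^0(G'^{\,t})\to H^0(\varphi (G'^{\,t}))\big)=H^1(L\cap G'^{\,t})=H^1(Q^-_{t,t}).
\end{gather*}
We obtain an exact sequence
\begin{equation}\label{eq:SES}
0\to H^1(Q^-_{t,t},w(t))\to X(w(t))\to H^0(Q^+_{t,t},w(t))\to0,
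\end{equation}
which maps naturally to the same sequence for $t'$. On the outer terms, this map factors as
\begin{gather*}
H^0(Q^+_{t,t},w(t))\to H^0(Q^+_{t,t'},w(t))\hookrightarrow H^0(Q^+_{t,t'},w(t'))\hookrightarrow H^0(Q^+_{t',t'},w(t')),\\
H^1(Q^-_{t,t},w(t))\twoheadrightarrow H^1(Q^-_{t,t'},w(t))\twoheadrightarrow H^1(Q^-_{t,t'},w(t'))\to H^1(Q^-_{t',t'},w(t')).
\end{gather*}
The star $Q^+_{t,t'}$ is a quotient of $G^t$, so its $H^1$ vanishes at both windows. The star $Q^-_{t,t'}$ embeds in $L/L^{t'}$, so its $H^0$ vanishes at both windows. Up to sign, the dimensions of the four middle terms are thus Euler characteristics. They are finite by \eqref{eq:SES} and (R1). Since $\chi(R,w(t))=M(a(R)-tb(R))$ and $t\neq t'$, the first statement follows.

For the second statement, (R3) shows that the defect of $X(w(t))\to X(w(t'))$ tends to $0$ as $t\to2$, uniformly in $t'\in(2,t)$. It also shows that $\dim_\ell X(w(t))\to\theta(X)$. Let $\alpha(t)$ be the normalized dimension of the first term of \eqref{eq:SES}. Then $\alpha(t)\leq\alpha(t')+o(1)$ uniformly in $t'$, so $\alpha(t)$ has a finite limit $\alpha$ as $t\to2$.

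In the second factorization, the source has dimension $\alpha+o(1)$ and the composite has kernel $o(1)$. The middle terms therefore have dimension $\alpha+o(1)$. In the first factorization, the target has dimension $\theta(X)-\alpha+o(1)$ and the composite has cokernel $o(1)$. The middle terms therefore have dimension $\theta(X)-\alpha+o(1)$. So the affine function
$$x\longmapsto(\bar a-x\bar b)(Q^+_{t,t'})-(\bar a-x\bar b)(Q^-_{t,t'})$$
equals $\theta(X)+o(1)$ at $x=t$ and at $x=t'$. As $t'-2\leq t-t'$, the same is true at $x=2$.
\end{proof}

\subsubsection{Comparison with the derived quotients}

Fix a type and a sign. Let $\psi(t,t')$ be $\bar a(Q^\pm_{t,t'})$ for the column type, and $\bar b(Q^\pm_{t,t'})$ for the row type. This function is nonincreasing in $t$ and nondecreasing in $t'$.

Let $P=\eps M\Pi$, with $\eps$ fixed and small. For a star $R$, let $R[P]$ be the sum of the terms of \eqref{eq:Cx} that are indexed by the added columns, or by the deleted rows. This is an exact functor of $R$, and it is additive in $P$. We have $\dim_\ell Q^\pm_{t,t'}[P]=\eps|\Pi|\,\psi(t,t')$. For both types, there is an exact sequence
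$$0\to H^0(R,v)\to H^0(R,\tilde v)\xrightarrow{\ \partial\ }R[P]\to H^1(R,v),$$
where $\partial$ reads the coordinates on the added columns, or the values on the deleted rows. Let $R\langle v\rangle$ be the image of $\partial$.

Choose rational numbers $t_+>c>t_->t'_+>c'>t'_->0$. For small $\eps$, the slopes of $v$ and $\tilde v$ lie between $t_-$ and $t_+$, and those of $v'$ and $\tilde v'$ lie between $t'_-$ and $t'_+$. For $R\in\{G,G',L\}$, Lemma \ref{Lem:Van} then gives
\begin{equation}\label{eq:Incl}
R^{t_+}[P]\subset R\langle v\rangle\subset R^{t_-}[P],\qquad R^{t'_+}[P]\subset R\langle v'\rangle\subset R^{t'_-}[P].
\end{equation}
Apply the snake lemma to $\varphi$ and to the sequences $0\to H^0(R,v)\to H^0(R,\tilde v)\to R\langle v\rangle\to0$, for $R=G'$ and $R=G$. The map $X(v)\to X(\tilde v)$ is found to have cokernel $G\langle v\rangle/\varphi(G'\langle v\rangle)$ and kernel $(L[P]\cap G'\langle v\rangle)/L\langle v\rangle$. By \eqref{eq:Der},
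$$X^+(P)=G\langle v\rangle\sq\varphi(G'\langle v'\rangle),\qquad X^-(P)=\big(L[P]\cap G'\langle v\rangle\big)\sq L\langle v'\rangle .$$
These identifications commute with enlarging $P$, the maps $R[P]\to R[P']$ being extensions by zero. They also commute with enlarging the other windows. From \eqref{eq:Incl}, we get
\begin{equation}\label{eq:Sand}
\eps|\Pi|\,\psi(t_+,t'_-)\leq\dim_\ell X^\pm(P)\leq\eps|\Pi|\,\psi(t_-,t'_+).
\end{equation}
More precisely, there is a natural map
\begin{equation}\label{eq:Nat}
X^\pm(P)\longrightarrow Q^\pm_{t_-,t'_-}[P]
\end{equation}
whose rank is at least the left-hand side of \eqref{eq:Sand}.

\subsubsection{End of the proof}

Call a pair $(c,c')$ \emph{good} if $\psi(t,t')$ has a limit when $(t,t')$ tends to $(c,c')$ through rational pairs, for both types, both signs and all macroscopic values of the other arguments. By monotonicity, each line $c+c'=\text{const}$ contains at most countably many pairs that are not good. So almost every pair is good.

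Fix a good pair and denote the limit by $\psi(c,c')$. By \eqref{eq:Sand},
\begin{equation}\label{eq:Val}
\dim_{\ell+1}X^\pm(\Pi)=|\Pi|\,\psi(c,c').
\end{equation}
With Lemma \ref{Lem:Euler}, this proves (R1) and the limit formula of the proposition.

We turn to (R2). In a direction $j\leq\ell$, it is inherited from $X$, because the constructions \eqref{eq:Der} preserve direct sums and isomorphisms modulo null families. In direction $\ell+1$, let $\Pi$ and $\Pi'$ be disjoint, and compose
$$X^\pm(\Pi)\oplus X^\pm(\Pi')\longrightarrow X^\pm(\Pi\cup\Pi')$$
with \eqref{eq:Nat}. The result is the direct sum of the maps \eqref{eq:Nat} for $\Pi$ and for $\Pi'$. Letting $t_\pm\to c$ and $t'_\pm\to c'$, we see that the displayed map has rank at least $(|\Pi|+|\Pi'|)\,\psi(c,c')$ for $\dim_{\ell+1}$. By \eqref{eq:Val}, its defect is $0$.

It remains to prove (R3). Let $\mbf w^n\leq\mbf w$ be as in (R3), in the directions beyond $\ell+1$. Let $\psi$ refer to $\mbf w$, and let $\psi_n$ refer to $\mbf w^n$. Define $\psi'_n$ in the same way from the image of $Q^\pm_{t,t'}(\mbf w^n)\to Q^\pm_{t,t'}(\mbf w)$. By \eqref{eq:Incl}, the bounds \eqref{eq:Sand} hold, with $\psi'_n$, for the rank of $X^\pm(P,\mbf w^n)\to X^\pm(P,\mbf w)$.

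Take $h>0$ small. Form the derived quotients for the two auxiliary pairs $(c+2h,c'-2h)$ and $(c-2h,c'+2h)$, with $\Pi=[0,1)$ and with one small value of $\eps$ that depends only on $h$. They involve only finitely many macroscopic windows in direction $\ell+1$. By (R3) for $X$ and by \eqref{eq:Der}, their transition maps from $\mbf w^n$ to $\mbf w$ have defect tending to $0$.

Now let $(t,t')$ be a rational pair within $h$ of $(c,c')$. By \eqref{eq:Sand}, the number $\eps\psi_n(t,t')$ lies between the dimensions of the two auxiliary quotients at $\mbf w^n$, and $\eps\psi'_n(t,t')$ lies between the ranks of their transition maps. We let $n\to\infty$ and use \eqref{eq:Sand} once more, at $\mbf w$. All limit points of $\psi_n(t,t')$ and of $\psi'_n(t,t')$ are then seen to lie between two values of $\psi$ taken within $3h$ of $(c,c')$. As $h\to0$, these values tend to $\psi(c,c')$.

Consequently, for the quotient derived at $(c,c')$, both the dimension at $\mbf w^n$ and the rank of the transition map to $\mbf w$ tend to the dimension at $\mbf w$. This is (R3). \qed

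\subsection{Proof of Proposition \ref{Prop:Last}}

Here $X=Y\sq Z$ is a function of the product set $P_1\times\dots\times P_k\subset\Z^k$. We claim that each translation of $\Z^k$ is realized on all the spaces $Y$ and $Z$ at once by a semilinear bijection.

In a direction of column type, this is Lemma \ref{Lem:Sym}(1). In a direction $j$ of row type, Lemma \ref{Lem:Sym}(2) with $\pi(i)=i+1$ translates the rows, but changes $S$ into $S+1$. Since the first derivation is of column type, we have $j\neq1$, and all the sets of rows in direction $1$ are unions of $N$-blocks. Rotating these blocks by $-1$ restores $S$ and changes no window. This proves the claim.

Put $\theta=\theta(X)$, $u_j=\eps_jM$ and $u=\prod_ju_j$. For $\mbf p\in\Z^k$ and $n\geq1$, let
$$C_{\mbf p}=\mbf p+\prod_j[0,u_j),\qquad \Lambda_n=\prod_j[-nu_j,nu_j).$$
By (R2) and the claim, a box $\Lambda$ with sides $n_ju_j$, $n_j\in\mathbb N$, satisfies $\dim_kX(\Lambda)=\theta\prod_j n_j$. Moreover, up to a null family, $X(\Lambda)$ is spanned by the images of the $X(C_{\mbf p})$ with $C_{\mbf p}\subset\Lambda$.

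Fix a large $n$. Choose actual values of $\eps_k,\dots,\eps_1$ and $\nu$ for which the finitely many instances of these two facts used below hold with an error at most $u$. Order $\Z^k$ lexicographically, and consider the integer
$$\mu=\dim\ Y(C_{\mbf 0})\sq\Big(Z(\Lambda_{n+1})+\sum_{\mbf p\in\Lambda_n,\ \mbf p<\mbf 0}Y(C_{\mbf p})\Big).$$

First take $\Lambda=\prod_j[0,(n+1)u_j)$. In $X(\Lambda)$, add the images of the $X(C_{\mbf p})$ for $\mbf p\in\prod_j[0,nu_j)$, in increasing order. After translation by $-\mbf p$, the box $\Lambda$ lies in $\Lambda_{n+1}$ and the earlier points lie in $\Lambda_n$. Each step therefore raises the dimension by at least $\mu$. As there are $n^ku$ steps,
$$\mu\,n^k\leq\theta(n+1)^k+1 .$$

Next take $\Lambda=\prod_j[0,n^2u_j)$, and consider all the $\mbf p$ with $C_{\mbf p}\subset\Lambda$. Call $\mbf p$ interior if $\mbf p+\Lambda_{n+1}\subset\Lambda$. The other sets $C_{\mbf p}$ lie in $2k$ boxes along the faces of $\Lambda$, of thickness $(n+2)u_j$. Their images span a space of dimension at most $2k\big(\theta(n+2)n^{2k-2}+1\big)u$. Starting from this space, add the interior points in increasing order. Each step now raises the dimension by at most $\mu$. Hence
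$$\theta n^{2k}-2\leq\mu\,n^{2k}+2k\big(\theta(n+2)n^{2k-2}+1\big).$$

The two inequalities give $|\theta-\mu|=O(1/n)$, with a constant that depends only on $k$ and $\theta$. Since $\mu$ is an integer and $n$ is arbitrary, $\theta$ is an integer. \qed

\section{Proof of Theorem \ref{Th:Rank}}\label{Sec:Rank}

We keep the parameters of Proposition \ref{Prop:Par} and compute the limit along the ultrafilter. We argue by induction on the number of directions, which the last statement of that proposition allows.

Let $G$ be the star of $\cK(\,\cdot\,,w(2),\dots,w(2))$ in direction $1$. Then $\bar a(G)=1$. We claim that
$$\beta:=\bar b(G)=\min(1,2^{k-1}\delta).$$
If $k=1$, then $\dim G_s$ is the indicator of $s\in S$, and $\beta=\delta$. If $k\geq2$, then $W_s$ is the space $\cK_{S-s}(w(2),\dots,w(2))$ formed with the directions $2,\dots,k$. Its dimension does not depend on $s$, by Lemma \ref{Lem:Sym}(2). The claim then follows from the induction hypothesis.

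Let $\Psi(t)$ be the limit of $M^{1-k}\max_{R\subset G}(a(R)-tb(R))$. This function is $1$-Lipschitz. Taking $R=0$ and $R=G$, we get $\Psi(t)\geq\max(0,1-t\beta)$. By \eqref{eq:Flat}, the limit of $M^{-k}\dim\cK(w(2),\dots,w(2))$ is $\Psi(2)$.

For the quotient of stage $0$, we have $G'=0$ and $Q^+_{t,t'}=G^t$. Let $(c,c')$ be a good pair. By \eqref{eq:Val} and Theorem \ref{Th:Int}, the number $\bar a(G^t)$ tends to an integer when $t\to c$ through rational values. This integer is $0$ or $1$.

If it is $0$, then $\Psi(c)\leq0$. Suppose that it is $1$. Since $\xi_1$ has order $N$, evaluation at any $B$ distinct residues $s$ maps $G_*$ onto the direct sum of the corresponding $G_s$. The same is then true for $G/G^t$. Averaging over all the sets of $B$ residues, we obtain
$$b(G)-b(G^t)\leq a(G)-a(G^t).$$
So $\bar b(G^t)\to\beta$, and $\Psi(c)=1-c\beta$.

In both cases, $\Psi(c)=\max(0,1-c\beta)$. Letting $c\to2$, we conclude that
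$$1-\Psi(2)=\min(1,2\beta)=\min(1,2^k\delta).$$
This completes the proof of Theorem \ref{Th:Rank}, and with it the proofs of Theorems \ref{Th:Code}, \ref{Th:Trace} and \ref{Th:UP}. \qed

\section{Conclusion and perspectives}

As a function of the exponent $\gamma$, the limiting relative distance of dual BCH codes is a staircase, of which the Carlitz--Uchiyama bound gives the first step. Our results leave three questions open.
\begin{enumerate}
\item The proof proceeds by compactness and gives no explicit value of $\tau$. A power saving in the error term of Theorem \ref{Th:Code} would require a quantitative form of Section \ref{Sec:Int}.
\item When $\Delta$ is a constant multiple of $q^{r/(r+1)}$, Theorem \ref{Th:Code} and monotonicity only place the relative distance asymptotically between $2^{-r-1}$ and $2^{-r}$. We do not know the profile of this transition.
\item Theorems \ref{Th:Trace} and \ref{Th:UP} hold in every characteristic, but we have shown them to be optimal only in characteristic two. In characteristic zero, the indicator of a subgroup of index $k$ shows that the best constant in Theorem \ref{Th:UP} lies between $2^{1-k}$ and $1/k$.
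\end{enumerate}

\end{document}
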